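\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem*{qst}{Question}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\per}{\chi_{\mathrm{per}}}
\newcommand{\inv}{\chi_{\mathrm{inv}}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\intr}{\operatorname{int}}

\title{On periodic orbits, ergodicity and stickiness for the standard map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how much of the ergodic theory of an area-preserving surface diffeomorphism is decided by its periodic orbits. We assume positive topological entropy and no saddle connections. We prove that the infimum of the Lyapunov exponents over periodic orbits equals the infimum over all invariant measures. If this number is positive, the map is Bernoulli with respect to area on the whole surface. In the other direction, when periodic points are non-degenerate, exponential mixing on any invariant set of positive area forces that set to have full area and the periodic exponents to be bounded away from zero. It follows that every standard map is Bernoulli or has periodic orbits with arbitrarily small exponent. It also follows that, outside a countable set of parameters, a single elliptic orbit prevents the stochastic sea from mixing exponentially.
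\end{abstract}

\maketitle

\section{Introduction}

The phase portrait of a typical area-preserving surface map is believed to be mixed. A region of positive area with nonzero Lyapunov exponents, the \emph{stochastic sea}, should surround a collection of elliptic islands. Near integrable systems the islands come from KAM theory, and far from them they are created by homoclinic tangencies. Little is known about how the two kinds of behavior constrain each other.

The usual testing ground is the standard family $f_k$ of Chirikov and Taylor. Duarte \cite{Du} found infinitely many islands for a residual set of large parameters, and Gorodetski \cite{Gor} showed that for generic large parameters the chaotic orbits have full Hausdorff dimension. The existence of the sea, asked for by Sinai \cite{Sin}, was established only recently. OpenAI \cite{OAI} proved that the metric entropy is positive for all large $k$, and Slijep\v{c}evi\'c \cite{Sli} proved that it equals $\log k+O(1)$. It is still unknown whether $f_k$ is ergodic for any value of $k$. The expected picture is the following.

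\begin{conjecture}[Carleson \cite{Car}]
The proportion of parameters near $k$ that have an elliptic island goes to zero as $k\to\infty$.
\end{conjecture}

De Simoi \cite{DS} proved this for islands whose orbit passes once through the critical region, and showed that almost every large parameter has finitely many such islands. Both the conjecture and this theorem speak only of periodic orbits. Their bearing on ergodic theory rests on two further expectations. The first is that periodic orbits are the only obstruction to ergodicity.

\begin{qst}
Suppose that all periodic orbits are hyperbolic, with exponents bounded away from zero. Is the map ergodic, with positive metric entropy?
\end{qst}

Katok's closing lemma \cite{Kat} approximates hyperbolic measures by periodic orbits. It says nothing about measures with zero exponent, and the area could a priori be made of those. Ma\~n\'e's closing lemma \cite{Man} handles all measures, but needs a $C^1$ perturbation of the map, which is not available inside a given family.

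The second expectation is that an island affects the sea around it. Since the work of Karney \cite{Kar} and Chirikov and Shepelyansky \cite{CS}, computations have shown that chaotic orbits stick to islands, and that correlations and recurrence statistics decay slowly.

\begin{qst}
Does an elliptic orbit prevent the sea from mixing exponentially fast?
\end{qst}

Here the slow orbits inside the island are of no use. One must find enough slow orbits in the sea, with no control on the boundary of the island or on the density of the sea near it.

We answer both questions affirmatively, on every closed orientable surface. Loosely stated, for maps with positive topological entropy, no saddle connections and no degenerate periodic points, our Main Theorem gives the implications
\[
\begin{gathered}
\text{exponential mixing on some set of positive area}\\
\Longrightarrow\ \text{periodic exponents are bounded away from zero}\\
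\Longrightarrow\ \text{the area is Bernoulli on the whole surface.}
\end{gathered}
\]
For the standard family the second implication holds for every parameter, and the first for all but countably many. Thus a quantitative form of Carleson's conjecture would imply ergodicity for most large parameters. On the other hand, on an open and dense set of large parameters, up to a countable set, the sea of \cite{OAI,Sli} does not mix exponentially.

In dimension one, the relations between periodic exponents, exponents of invariant measures and exponential mixing are the subject of the theorems of Nowicki and Sands \cite{NS} and of Przytycki, Rivera-Letelier and Smirnov \cite{PRS}. Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKR} proved that an exponentially mixing smooth measure has a positive exponent and is Bernoulli. Sufficient conditions for exponential mixing on surfaces are given in \cite{BCS2,LuY,COSY}. We know of no earlier proof of either implication above.

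The proof cuts the surface into cells along long pieces of the invariant manifolds of one saddle $p$, as in a Yoccoz puzzle. Regions bounded by stable and unstable arcs were used in \cite{RHTU,BCS1} to study hyperbolic measures. We use them to study arbitrary measures. The cell that follows a given orbit for $n$ steps always touches the local unstable manifold of $p$. We show that the orbits of the contact points expand no faster than the given orbit, although they need not stay close to it. These orbits can be closed up, and they are surrounded by a definite amount of the sea. For twist maps, related orbits asymptotic to the boundary of a zone of instability were constructed by Le Calvez \cite{LC} and Mather \cite{Mat2}.

We do not prove Carleson's conjecture, and we do not exhibit an ergodic parameter. We also do not obtain the power law seen in computations: our lower bounds are only subexponential.

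Section~\ref{s_def} contains the statements and the results we take from the literature. In Section~\ref{s_cells} we construct the cells, and in Section~\ref{s_proof} we prove the Main Theorem. Three technical lemmata are proved in the appendix.

\section{Definitions and statement of results}\label{s_def}

Let $M$ be a closed connected orientable surface with a smooth area form, and let $m$ be the normalized area. Throughout, $f$ is a $C^2$ diffeomorphism of $M$ preserving $m$. We fix a Riemannian metric inducing the area form, so that $\|Df^n(x)\|\ge1$. For an invariant probability measure $\nu$, the exponent $\chi(x)=\lim\frac1n\log\|Df^n(x)\|$ exists almost everywhere, and
\begin{equation}\label{e_chi}
\chi(\nu):=\int\chi\,d\nu=\inf_{N\ge1}\frac1N\int\log\|Df^N\|\,d\nu .
\end{equation}
An ergodic measure is \emph{hyperbolic} if $\chi(\nu)>0$. Let $\inv(f)$ be the infimum of $\chi(\nu)$ over ergodic measures, and let $\per(f)$ be the infimum over measures carried by a periodic orbit. We write $e_n(x)=\frac1n\sum_{j<n}\delta_{f^jx}$ for the empirical measures.

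A \emph{saddle} is a hyperbolic periodic point $q$, and $O(q)$ is its orbit. Its four \emph{branches} are the two halves of $W^s(q)\setminus\{q\}$ and the two halves of $W^u(q)\setminus\{q\}$.

\begin{mydef}
A \emph{saddle connection} is a stable branch of a saddle which is also an unstable branch of a saddle, possibly the same one. A point of period $N$ is \emph{degenerate} if an eigenvalue of $Df^N$ at this point is a root of unity.
\end{mydef}

\begin{mydef}
Let $S$ be an invariant set of positive area, and let $\mu$ be the normalized restriction of $m$ to $S$. Put
\[
\Cor_n(\varphi,\psi)=\int\varphi\cdot\psi\circ f^n\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu .
\]
We say that $f$ is \emph{exponentially mixing on $S$} if for every pair $\varphi,\psi\in C^\infty(M)$ there are $C,\gamma>0$ with $|\Cor_n(\varphi,\psi)|\le Ce^{-\gamma n}$ for all $n\geq0$.
\end{mydef}

For an open set $V$ we denote by $\tau_V$ the first return time to $V$.

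\begin{mthm}
Suppose that $f$ has positive topological entropy and no saddle connections.
\begin{enumerate}[(a)]
\item We have $\inv(f)=\per(f)$.
\item If every ergodic invariant measure is hyperbolic, in particular if $\per(f)>0$, then $(f,m)$ is Bernoulli and has positive entropy.
\end{enumerate}
Suppose in addition that $f$ has no degenerate periodic points.
\begin{enumerate}[(a)]\setcounter{enumi}{2}
\item If an iterate of $f$ is exponentially mixing on a set $S$ of positive area, then $m(S)=1$ and $\per(f)>0$.
\item If $f$ has an elliptic periodic point, then there is a saddle $p$ such that every sufficiently small open neighborhood $V$ of $p$ satisfies
\[
\lim_{n\to\infty}\frac1n\log m\{x\in V:\tau_V(x)>n\}=0 .
\]
\end{enumerate}
\end{mthm}

Following \cite{DS}, we write the standard family on $\R^2/\Z^2$ as
\[
f_k(x,y)=(y,\,-x+2y+k\cos2\pi y),\qquad k>0 .
\]

\begin{cor}\label{c_std}\leavevmode
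\begin{enumerate}[(a)]
\item For every $k>0$, the map $f_k$ is Bernoulli with positive entropy, or else $\per(f_k)=0$.
\item There is a countable set $\mathcal N$ with the following property. If $k\notin\mathcal N$ and $f_k$ has an elliptic periodic point, then no iterate of $f_k$ is exponentially mixing on any set of positive area, and the conclusion of item (d) of the Main Theorem holds.
\end{enumerate}
\end{cor}

Elliptic periodic points exist for $0<2\pi k<4$. By \cite{Du} they also exist for an open and dense set of large $k$, where by \cite{OAI,Sli} and \cite{Pes} there are ergodic components of positive area with nonzero exponents. Corollary~\ref{c_std} applies to each of these components.

The absence of saddle connections and of degenerate points is $C^r$ generic \cite{Rob}. The first assumption is used in an essential way: in the examples of \cite{Prz,BT} the chaotic region is separated from its complement by saddle connections. The hypothesis $\per(f)>0$ involves no cone field and no bound on the angle between stable and unstable directions. Item (c) is quantitative: if the correlations of $f$ on $S$ are bounded by $C\|\varphi\|_{C^1}\|\psi\|_{C^1}e^{-\gamma n}$, the proof gives $\per(f)\ge\gamma/3$.

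We now collect the results that we use without proof. The first group belongs to Pesin theory.

\begin{thm}\label{t_pesin}\leavevmode
\begin{enumerate}[(a)]
\item \textup{(\cite{Pes,LY}; see \cite{BP}.)} Up to a null set, $\{\chi>0\}$ is a countable union of ergodic components of $m$ of positive area. Let $\mu$ be the normalized area on one of them. Its entropy is $\chi(\mu)$, and its conditional measures on unstable manifolds have positive continuous densities with respect to length. If all iterates of $f$ are ergodic for $\mu$, then $(f,\mu)$ is Bernoulli.
\item \textup{(\cite{RHTU}.)} If $f$ is topologically transitive, there is at most one such component.
\item \textup{(\cite{Kat,KM}; see \cite[Section 2]{BCS1}.)} If $\nu$ is ergodic and hyperbolic, then $\chi(\nu)$ is a limit of exponents of periodic orbits. If moreover $\nu$ has no atoms, there is a saddle $q$ such that, for $\nu$-almost every $x$:
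\begin{itemize}
\item $W^u(x)$ meets $W^s(O(q))$ transversally;
\item compact arcs of $W^u(x)$ and of $W^s(x)$ are $C^1$ limits of arcs of $W^u(O(q))$ and of $W^s(O(q))$, respectively.
\end{itemize}
If $\nu$ has positive entropy, $q$ may be taken to be any periodic point of a suitable horseshoe.
\end{enumerate}
\end{thm}

All but finitely many periodic points of a horseshoe have a transverse homoclinic point on each of their four branches \cite[Appendix 2]{PT}. In the last case of (c) we always choose $q$ with this property.

The second group comes from the theory of prime ends. A \emph{continuum} is a nonempty compact connected set. It is \emph{cellular} if it is the intersection of a sequence of closed discs, each contained in the interior of the previous one.

\begin{thm}\label{t_top}
Suppose that $f$ preserves orientation and has neither degenerate periodic points nor saddle connections. Let $K$ be an invariant continuum with more than one point.
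\begin{enumerate}[(a)]
\item \textup{(\cite{Mat}.)} An invariant branch of a fixed saddle is contained in $K$ or disjoint from $K$.
\item \textup{(\cite{Mat}, \cite[Theorem 1.2]{OC}.)} If $q$ is a fixed saddle with invariant branches, the four branches have the same closure. Each of them accumulates on $q$ through both adjacent quadrants.
\item \textup{(\cite{Mat}, \cite[Theorem 1.3]{OC}.)} An invariant component $U$ of $M\setminus K$ has finitely many ends. Its boundary is the union of their impressions $Z(b)$, which are continua with more than one point. The prime ends rotation number at each fixed end $b$ is irrational.
\item \textup{(\cite[Section 7]{KLN}.)} If the rotation number at a fixed end $b$ of $U$ is irrational, then $Z(b)$ contains no periodic point or is cellular.
\end{enumerate}
\end{thm}

Mather proved (b) and (c) under a stability assumption on elliptic points, which Oliveira and Contreras removed. His version suffices for items (a) and (b) of the Main Theorem.

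\section{Dynamically adapted cells}\label{s_cells}

In this section $f$ has positive topological entropy, no saddle connections and no degenerate periodic points. We first fix a saddle $p$ and the grid formed by its invariant manifolds. We then show that the grid isolates the typical points of all hyperbolic measures on its closure. Finally we follow the cells of the grid along an arbitrary ergodic measure.

\subsection{The reference saddle}
By the variational principle, Ruelle's inequality and Theorem~\ref{t_pesin}(c), there is a saddle $p$ with a transverse homoclinic point on each branch. We replace $f$ by an iterate which preserves orientation and fixes $p$, with eigenvalues $\lambda>1$ and $\lambda^{-1}$. By Theorem~\ref{t_top}(b),
\[
H:=\cl W^u(p)=\cl W^s(p).
\]

Hartman's theorem \cite{Har} gives $C^1$ coordinates $(\xi,\eta)$ around $p$, covering the square $Q=[-2\lambda,2\lambda]^2$, in which
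\[
f(\xi,\eta)=(\lambda\xi,\lambda^{-1}\eta)
\]
whenever both points lie in $Q$. We call this a \emph{linear chart}. Every fixed saddle with positive eigenvalues has linear charts with arbitrarily small domain. For $i\ge0$ put
\[
W^u_i=f^i\big([-1,1]\times\{0\}\big),\qquad W^s_i=f^{-i}\big(\{0\}\times[-1,1]\big),\qquad X_i=W^u_i\cup W^s_i .
\]
These compact sets increase with $i$. For $x\notin X_i$, the \emph{cell} $D_i(x)$ is the component of $M\setminus X_i$ containing $x$.

Each stable branch has a transverse homoclinic point with $1<|\eta|\le\lambda$. Hence, for some $\rho\in(0,1)$, the curve $W^u(p)$ contains two graphs $\beta_\pm$ over $\{|\xi|\le\rho\}$, lying in $\{1<\pm\eta<2\lambda\}$. Let $R\subset Q$ be the closed region between them. Then $W^s_0\subset\intr R$ and $(1,0)\notin R$. A forward orbit that stays in $R$ lies in $W^s(p)$.

\begin{lem}\label{l_return}
There are $J\in\mathbb N$ and $\kappa>0$ with the following property. Every path in $R$ from $\{\xi=0\}$ to $\{|\xi|=\rho\}$ has a subpath whose image under $f^J$ lies in $[-1,1]^2$ and joins $\{\xi<-2\kappa\}$ to $\{\xi>2\kappa\}$.
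\end{lem}

\begin{proof}
Both unstable branches have transverse homoclinic points. So there are compact intervals $\sigma_\pm\subset\{0<\pm\xi<1,\ \eta=0\}$, an integer $i$ and $\kappa>0$ such that each $f^i(\sigma_\pm)$ lies in $(-1,1)^2$ and joins $\{\xi<-2\kappa\}$ to $\{\xi>2\kappa\}$.

Take $j$ with $\lambda^{-j}<\rho$, and stop the given path when it first reaches $|\xi|=\lambda^{-j}$. Its $j$-th image goes from $\{\xi=0\}$ to $\{|\xi|=1\}$ inside $\{|\eta|\le2\lambda^{1-j}\}$. It therefore has a subpath running over $\sigma_+$ or $\sigma_-$ from one end to the other. If $j$ is large enough, independently of the path, we can take $J=i+j$.
\end{proof}

\subsection{Crossings and frames}
We cannot assume that invariant manifolds meet transversally, so we use topological crossings, as in \cite{BW}. Let $W$ be an invariant manifold or a branch. An arc $\alpha$ \emph{crosses} $W$ if there are a closed disc $D\supset\alpha$ and a compact arc $\sigma\subset W$ such that:
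\begin{itemize}
\item $\sigma$ lies in $D$ and meets $\partial D$ exactly at its two endpoints;
\item $\alpha$ avoids these endpoints and joins the two components of $D\setminus\sigma$.
\end{itemize}
A curve crosses $W$ if one of its compact arcs does. Transverse intersections are crossings.

The next two lemmata also hold with stable and unstable interchanged.

\begin{lem}\label{l_incl}
Let $q$ be a fixed saddle with positive eigenvalues, and let $W$ be an invariant unstable manifold or branch which crosses $W^s(q)$. Work in a linear chart at $q$.
\begin{enumerate}[(a)]
\item For every $\delta>0$, $W$ contains an arc in $\{|\xi|\le1,\ |\eta|<\delta\}$ joining $\{\xi=-1\}$ to $\{\xi=1\}$. If $W$ crosses the upper (lower) stable branch, this arc can be taken in $\{\eta>0\}$ (in $\{\eta<0\}$).
\item For every compact arc $\alpha_0\subset W^u(q)$, $W$ contains arcs that lie arbitrarily close to $\alpha_0$ and have endpoints arbitrarily close to those of $\alpha_0$.
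\end{enumerate}
\end{lem}

\begin{proof}
Let $\alpha\subset W$, $D$ and $\sigma$ be as in the definition. Let $V\subset D$ be a thin strip along $\sigma$ containing $\alpha\cap\sigma$ in its interior. Only finitely many components of $\alpha\setminus\sigma$ leave $V$. They include the first and the last, which lie on different sides of $\sigma$, so two consecutive ones lie on different sides. Hence $\alpha$ has a subarc in $V$ with endpoints on opposite sides of $\sigma$.

Choose $N$ such that $f^N(\sigma)$ lies well inside the chart, on the $\eta$-axis, and then take $V$ thin enough. The image of the subarc lies in the chart and joins $\{\xi<0\}$ to $\{\xi>0\}$. In the case of a branch it lies in the corresponding half plane. Its further iterates give (a). For (b), pull $\alpha_0$ back into $(-1,1)\times\{0\}$, apply (a), and push forward.
\end{proof}

\begin{mydef}
A \emph{frame} at a point $b$ consists of a homeomorphism from a neighborhood of $b$ onto $(-2,2)^2$, sending $b$ to the origin, and of four compact arcs in this neighborhood. The two \emph{horizontal} arcs lie in $\{0<\eta<1\}$ and $\{-1<\eta<0\}$ respectively, and each joins $\{\xi<-1\}$ to $\{\xi>1\}$. The two \emph{vertical} arcs are defined by interchanging $\xi$ and $\eta$. The \emph{size} of the frame is the diameter of the neighborhood.
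\end{mydef}

These conditions are open. An arc of a frame may therefore be replaced by a nearby arc of the kind given by Lemma~\ref{l_incl}(b).

\begin{lem}\label{l_frame}
Consider a frame at $b$.
\begin{enumerate}[(a)]
\item The four arcs separate $b$ from the complement of the square $(-1,1)^2$.
\item Suppose that the vertical arcs lie in stable manifolds. Let $W$ be an unstable manifold or branch which has $b$ in its closure, avoids the horizontal arcs, and is not contained in the square. Then $W$ crosses the stable manifold containing one of the vertical arcs.
\end{enumerate}
\end{lem}

\begin{proof}
Take a path starting very near $b$, and stop it when it first reaches the boundary of the square. Suppose that it ends on the top side. Together with the vertical segment below its starting point, it joins the bottom side to the top side. So it meets the upper horizontal arc. The other three sides are symmetric, which proves (a).

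In (b), such a path can be taken in $W$, and it must end on the left or right side. It then passes from one side of the corresponding vertical arc to the other.
\end{proof}

\subsection{Enclosed points}
\begin{mydef}
A point $b$ is \emph{enclosed} if for every $\eps>0$ there is a compact subset $Y$ of some $X_i$ such that $b$ lies in a component of $M\setminus Y$ of diameter less than $\eps$.
\end{mydef}

Enclosed points form a $G_\delta$ set. If $b$, $Y$ and $i$ are as in the definition, then a cell $D_i(x)$ whose closure meets the small component is contained in it. In particular,
\begin{equation}\label{e_encl}
b\text{ enclosed and }b\in\cl D_i(x)\text{ for all }i\quad\Longrightarrow\quad x=b .
\end{equation}
By Lemma~\ref{l_frame}(a), a point is enclosed if it has arbitrarily small \emph{$p$-frames}, meaning frames with horizontal arcs in $W^u(p)$ and vertical arcs in $W^s(p)$.

The following lemma is where saddle connections must be excluded. It is proved in Appendix~\ref{a_sym}.

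\begin{lem}\label{l_sym}
If $q\in H$ is a saddle, then $p$ belongs to the closure of each branch of $q$.
\end{lem}

\begin{prp}\label{p_encl}
If $\nu$ is an ergodic hyperbolic measure with $\nu(H)=1$, then $\nu$-almost every point is enclosed. In particular every saddle in $H$ is enclosed.
\end{prp}

\begin{proof}
\emph{The point $p$.} The curve $W^u(p)$ crosses both stable branches of $p$, and $W^s(p)$ crosses both unstable ones. Lemma~\ref{l_incl}(a) gives arbitrarily small $p$-frames at $p$.

\emph{Other saddles.} Let $q\in H$ be a saddle, $q\ne p$. Pass to an iterate fixing $q$ and its branches, and let $\Gamma$ be an unstable branch of $q$. It is disjoint from $W^u(p)$ and, by Lemma~\ref{l_sym}, accumulates on $p$. Lemma~\ref{l_frame}(b), applied to a small $p$-frame at $p$, shows that $\Gamma$ crosses $W^s(p)$.

By Lemma~\ref{l_incl}(a), $\Gamma$ then contains an arc traversing the square $[-1,1]^2$ at $p$ from left to right inside $\{|\eta|<1/2\}$. The segment $W^s_0$ crosses this arc. Thus $W^s(p)$ crosses both unstable branches of $q$. Symmetrically, $W^u(p)$ crosses both stable branches of $q$. Lemma~\ref{l_incl}(a), now at $q$, gives arbitrarily small $p$-frames at $q$.

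\emph{Measures without atoms.} Let $q$ be given by Theorem~\ref{t_pesin}(c). Let $\Lambda$ be a compact subset of a Pesin block, of small diameter, at whose points the conclusions of that theorem hold. Countably many such sets cover almost every point. In a box around $\Lambda$, the local unstable manifolds of points of $\Lambda$ are graphs that depend continuously on the point, and any two are equal or disjoint. They are ordered by their intersections with a transversal.

Each of these graphs has measure zero, because its backward iterates shrink and $\nu$ has no atoms. A subset of $\R$ has only countably many points that are isolated from one side. So for almost every $x\in\Lambda$ the graph through $x$ is a limit of other graphs from above and from below. The same holds for stable manifolds. In a chart that straightens the two local manifolds of $x$, we obtain arbitrarily small frames at $x$. By Theorem~\ref{t_pesin}(c) we may take their horizontal arcs in $W^u(O(q))$ and their vertical arcs in $W^s(O(q))$.

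If $q=p$ we are done. Otherwise $W^u(p)$ avoids the horizontal arcs and accumulates on $x\in H$. By Lemma~\ref{l_frame}(b) it crosses the stable manifold of a point of $O(q)$. Being invariant, it crosses the stable manifold of every point of $O(q)$. By Lemma~\ref{l_incl}(b), applied to an iterate, we can replace the horizontal arcs by arcs of $W^u(p)$. The vertical arcs are treated in the same way, so $x$ has arbitrarily small $p$-frames.
\end{proof}

\subsection{Cells along an orbit}
Let $\nu\ne\delta_p$ be any ergodic measure. It need not be hyperbolic or carried by $H$. By Poincar\'e recurrence it gives no mass to $W^s(p)\cup W^u(p)$. Fix a point $z$ outside these two curves such that $e_n(z)\to\nu$. Define
\[
C_n=\text{the component of }M\setminus(W^u_0\cup W^s_n)\text{ containing }z,\qquad T_n=W^u_0\cap\cl C_n .
\]
The following proposition is the core of the paper.

\begin{prp}\label{p_key}\leavevmode
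\begin{enumerate}[(a)]
\item The compact sets $T_n$ are nonempty and decreasing. For infinitely many $n$, the set $T_n$ contains an interval whose image under $f^n$ is a path in $R$ from $\{\xi=0\}$ to $\{|\xi|=\rho\}$.
\item If $y\in T_n$ and $i\le j\le n-i$, then $f^jy\in\cl D_i(f^jz)$.
\item If $y_n\in T_n$, then every limit point $\nu'$ of the measures $e_n(y_n)$ satisfies
\[
\chi(\nu')\le\nu(H)\,\chi(\nu).
\]
\end{enumerate}
\end{prp}

\begin{proof}
(a) The sets $C_n$ decrease, so it suffices to prove the second assertion. Since $z\notin W^s(p)$, there are infinitely many $n$ with $f^nz\notin R$. Fix one, and let $D=f^n(C_n)$. This is the component of $M\setminus(W^u_n\cup W^s_0)$ containing $f^nz$.

The connected set $M\setminus\intr R$ meets $D$. It is not contained in $D$, since it contains $(1,0)\in W^u_n$. Hence it contains a point $w\in\partial D$. As $W^s_0\subset\intr R$, we have $w\in W^u_n\setminus W^s_0$. Follow $W^u_n$ from $w$ towards $p$, up to the first point $w'$ of $W^s_0$, and call this arc $\alpha$.

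We claim that $\alpha\subset\cl D$. Near a point of $\alpha\setminus\{w'\}$, the set $W^u_n\cup W^s_0$ is a single embedded smooth arc. Its complement in a small disc has one or two components, and each has the whole local arc in its closure. So $\cl D$ meets $\alpha\setminus\{w'\}$ in a set that is both open and closed in $\alpha\setminus\{w'\}$. This set contains $w$, which proves the claim. Consequently $f^{-n}(\alpha)\subset T_n$.

Now follow $\alpha$ from $w'$ to its first point $w''$ on $\partial R$. The arcs $\alpha$ and $\beta_\pm$ are parts of the same injectively parametrized curve $W^u(p)$. So $\alpha$ can first meet $\beta_\pm$ only at an endpoint of $\beta_\pm$. In every case $w''$ lies on $\{|\xi|=\rho\}$, as required.

(b) The set $f^j(C_n)$ is connected and contains $f^jz$. It is disjoint from $W^u_j\cup W^s_{n-j}$, which contains $X_i$. Hence $f^j(C_n)\subset D_i(f^jz)$.

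(c) Along a subsequence, the measures $\frac1n\sum_{j<n}\delta_{(f^jz,\,f^jy_n)}$ converge to a measure $\omega$ on $M\times M$ with marginals $\nu$ and $\nu'$. The measure $\nu'$ is invariant and is carried by $H$. Consider the sets
\[
F_i=\{(x,b):\ x\in X_i\ \text{ or }\ b\in\cl D_i(x)\}.
\]
They are closed, because $D_i(x)$ is locally constant outside $X_i$. By (b), $\omega(F_i)=1$ for every $i$. Since $\nu(X_i)=0$, for $\omega$-almost every $(x,b)$ we have $b\in\cl D_i(x)$ for all $i$.

Apply Proposition~\ref{p_encl} to the ergodic components of $\nu'$. It shows that $\nu'$-almost every $b$ with $\chi(b)>0$ is enclosed. By \eqref{e_encl}, for $\omega$-almost every $(x,b)$ either $\chi(b)=0$ or $x=b\in H$. Therefore
\[
\chi(\nu')=\int\chi(b)\,d\omega(x,b)\le\int_H\chi\,d\nu=\nu(H)\chi(\nu).\qedhere
\]
\end{proof}

\section{Proof of main results}\label{s_proof}

We state four lemmata and deduce the Main Theorem from them. The first turns a bound on the exponents of limit measures into a bound on derivatives along a tube. It is proved in Appendix~\ref{a_tube}.

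\begin{lem}\label{l_tube}
Let $(y_n)$ be a sequence of points such that every limit point of $e_n(y_n)$ has exponent at most $\chi_0$, and let $\eps>0$. For all large $n$, all $0\le j\le n$ and all $w\in B(y_n,e^{-(\chi_0+2\eps)n})$,
\[
\|Df^j(w)\|\le e^{(\chi_0+\eps)n},\qquad \operatorname{dist}(f^jw,f^jy_n)\le e^{-\eps n}.
\]
\end{lem}

The second is a closing lemma for measures with zero exponent.

\begin{lem}\label{l_close}
In the setting of Section~\ref{s_cells}, if some ergodic measure has zero exponent, then $\per(f)=0$.
\end{lem}

For the last two, let $\mu$ be the normalized area on an invariant set $S$. We call a point $y$ \emph{thick} if $\liminf_{r\to0}r^{-2}\mu(B(y,r))>0$.

\begin{lem}\label{l_thick}
In the setting of Section~\ref{s_cells}, suppose that $\mu$ is ergodic and hyperbolic. Suppose also that $W^u(x)$ meets $W^s(p)$ transversally for a set of $x$ of positive $\mu$-measure. Then every point of $W^u_0$ is thick.
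\end{lem}

\begin{lem}\label{l_trap}
If $f$ is exponentially mixing on $S$, there is $\chi_*>0$ with the following property. If $y$ is thick and every limit point of $e_n(y)$ has exponent at most $\chi_0$, then $\chi_0\ge\chi_*$.
\end{lem}

\begin{proof}[Proof of the Main Theorem]
The hypotheses pass to iterates, and $\per$ and $\inv$ are multiplied by $N$ when $f$ is replaced by $f^N$. So we may use the normalization of Section~\ref{s_cells} whenever $f$ has no degenerate periodic points.

(a) Clearly $\inv\le\per$, and there is nothing to prove if $\per=0$. If $\per>0$, all periodic points are saddles, hence non-degenerate. By Lemma~\ref{l_close} every ergodic measure is hyperbolic. By Theorem~\ref{t_pesin}(c) its exponent is at least $\per$.

(b) Again all periodic points are saddles. Suppose that an ergodic measure $\nu$ has $\nu(H)=0$. Proposition~\ref{p_key}(a),(c) then gives an invariant measure with zero exponent, and its ergodic components contradict the hypothesis. So every ergodic measure is carried by $H$. Hence $m(H)=1$, and $H=M$ because $H$ is closed.

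Thus $W^s(p)$ and $W^u(p)$ are dense. Any nonempty open set contains an arc transverse to $W^s(p)$. By the inclination lemma, all large iterates of this arc meet any other given nonempty open set. So all iterates of the map are transitive. Moreover $\chi>0$ almost everywhere for $m$. By Theorem~\ref{t_pesin}(a),(b), $m$ is ergodic for all these iterates, and therefore for all iterates of the original map. By Theorem~\ref{t_pesin}(a), $(f,m)$ is Bernoulli with entropy $\chi(m)>0$.

(c) We may assume that $f$ itself is exponentially mixing on $S$. Then so is every iterate, and $\mu$ is ergodic for every iterate. Almost every $y\in S$ is a density point of $S$, hence thick, and satisfies $e_n(y)\to\mu$. Lemma~\ref{l_trap} gives $\chi(\mu)>0$, so $\mu$ has positive entropy.

Choose the saddle $p$ of Section~\ref{s_cells} by applying Theorem~\ref{t_pesin}(c) to $\mu$, and pass to an iterate. Let $\chi_*$ be the constant of Lemma~\ref{l_trap} for this iterate. By Lemma~\ref{l_thick}, all points of $W^u_0$ are thick. Taking $y=p$ in Lemma~\ref{l_trap} gives $\chi(\delta_p)\ge\chi_*$.

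Let $\nu$ be any other ergodic measure. By Proposition~\ref{p_key}(a) there is a point $y\in\bigcap_nT_n\subset W^u_0$. By Proposition~\ref{p_key}(c), every limit point of $e_n(y)$ has exponent at most $\chi(\nu)$. So $\chi(\nu)\ge\chi_*$. This shows $\per\ge\chi_*>0$. By (b), $m$ is ergodic for all iterates, and so $m(S)=1$.

(d) Let $g=f^N$ be the iterate used in Section~\ref{s_cells}, and let $z$ be an elliptic periodic point. Apply Proposition~\ref{p_key} to $g$ and the periodic measure of $z$, and take $y\in\bigcap_nT_n$. All limit points of the empirical measures of $y$ have zero exponent. This holds for $g$, and hence for $f$.

We claim that the forward $f$-orbit of $y$ does not accumulate on $p$. It suffices to show that its forward $g$-orbit accumulates on no point $q=f^l(p)$. This is clear if $q\notin H$. If $q\in H$, then $q$ is enclosed by Proposition~\ref{p_encl}. So there are $i$ and a compact set $Y\subset X_i$ such that the component $V'$ of $M\setminus Y$ containing $q$ misses the finite orbit of $z$. Then $V'$ is disjoint from the closure of each cell $D_i(g^jz)$. By Proposition~\ref{p_key}(b), $g^jy\notin V'$ for $j\ge i$. This proves the claim.

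Hence, for any small enough open neighborhood $V$ of $p$, there are $j_0$ and $\delta>0$ with $\operatorname{dist}(f^jy,V)>\delta$ for all $j\ge j_0$. Also $f^{-j_1}y\in V$ for some $j_1\geq0$, since $y\in W^u(p)$. Fix $\eps>0$ and let $B=B(y,e^{-2\eps n})$. By Lemma~\ref{l_tube}, for large $n$ each $w\in B$ satisfies $f^{-j_1}w\in V$, and $f^jw\notin V$ for $j_0\le j\le n$. Considering the last visit to $V$ before time $j_0$, we find
\[
B\subset\bigcup_{-j_1\le l<j_0}f^{-l}\{x\in V:\tau_V(x)>n-j_0\}.
\]
So $m\{x\in V:\tau_V(x)>n-j_0\}\ge c\,e^{-4\eps n}$ for some $c>0$ and all large $n$. Since $\eps$ is arbitrary, (d) follows.
\end{proof}

For the standard family we need one more lemma, proved in Appendix~\ref{a_ax}.

\begin{lem}\label{l_ax}
The set $\mathcal N$ of parameters $k>0$ for which $f_k$ has a degenerate periodic point is countable.
\end{lem}

\begin{proof}[Proof of Corollary~\ref{c_std}]
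A saddle connection of $f_k$ would lift to a connection between fixed saddles of a lift of an iterate of $f_k$ to $\R^2$. Such a lift extends to a holomorphic automorphism of $\C^2$, and by Ushiki's theorem \cite{Ush} it has no saddle connections. The topological entropy of $f_k$ is positive for every $k>0$; this follows from \cite{Ang} together with \cite{Ush}, see also \cite{Ol2}. Item (a) now follows from item (b) of the Main Theorem. An elliptic orbit gives $\per(f_k)=0$, so item (b) follows from Lemma~\ref{l_ax} and items (c) and (d) of the Main Theorem.
\end{proof}

\subsection{Proof of lemmata \ref{l_close}, \ref{l_thick} and \ref{l_trap}}
The linear chart at $p$ is $C^1$, so distances and derivatives computed in it are comparable to the Riemannian ones. Below, $C$ denotes constants independent of $n$.

\begin{proof}[Proof of Lemma~\ref{l_close}]
Let $\nu$ be ergodic with $\chi(\nu)=0$, so that $\nu\ne\delta_p$. Fix $\eps>0$. By Proposition~\ref{p_key}(c), Lemma~\ref{l_tube} applies with $\chi_0=0$ to every sequence $y_n\in T_n$. Hence, for all large $n$,
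\begin{equation}\label{e_slow}
\|Df^n(w)\|\le e^{\eps n}\qquad\text{whenever }\operatorname{dist}(w,T_n)<e^{-2\eps n}.
\end{equation}
By Proposition~\ref{p_key}(a) and Lemma~\ref{l_return}, for infinitely many $n$ there is an interval $I\times\{0\}\subset T_n$ with the following property. The map $F=f^{n+J}$ sends it into $[-1,1]^2$, and sends its endpoints into $\{\xi<-2\kappa\}$ and $\{\xi>2\kappa\}$ respectively.

Put $\ell=\lceil3\eps n/\log\lambda\rceil$ and $B=I\times[-2\lambda^{-\ell},2\lambda^{-\ell}]$. For large $n$, the bound \eqref{e_slow} holds on $B$. So $F(\xi,\eta)$ is within $Ce^{-2\eps n}$ of $F(\xi,0)$ for $(\xi,\eta)\in B$. Write $F=(F_1,F_2)$ in the chart. For large $n$ we get $F(B)\subset[-2,2]^2$, with $F_1<-\kappa$ on one vertical side of $B$ and $F_1>\kappa$ on the other. Also $\lambda^{-\ell}<\kappa$.

Consider on $B$ the map
\[
G(\xi,\eta)=\big(F_1(\xi,\eta)-\lambda^{-\ell}\xi,\ \ \eta-\lambda^{-\ell}F_2(\xi,\eta)\big).
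\]
Its first component has opposite signs on the two vertical sides. Its second component is nonnegative on the top side and nonpositive on the bottom side. By the Poincar\'e--Miranda theorem, $G$ has a zero $w=(\xi,\eta)$.

Then $F(w)=(\lambda^{-\ell}\xi,\lambda^\ell\eta)$. The next $\ell$ iterates of this point stay in $Q$, and the last of them is $w$. So $f^{n+J+\ell}(w)=w$, and
\[
\|Df^{n+J+\ell}(w)\|\le Ce^{\eps n}\lambda^\ell\le Ce^{4\eps n}.
\]
Letting $n\to\infty$ gives $\per(f)\le4\eps$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l_thick}]
Iterate the transverse intersections forward. We find that, for a set of $x$ of positive measure, $W^u(x)$ contains a compact arc in $[-1,1]^2$ joining $\{\xi<0\}$ to $\{\xi>0\}$.

Let $\mathcal P$ be a measurable partition subordinate to the unstable manifolds \cite{LY}. By recurrence, for almost every $x$ each compact arc of $W^u(x)$ lies in the atom of $f^j\mathcal P$ through $x$, for some $j$. Using Theorem~\ref{t_pesin}(a), we can therefore find $j$, $c>0$ and a family of atoms of $f^j\mathcal P$ of positive total measure with the following property. Each of them contains an arc in $[-1,1]^2$ that joins $\{\xi\le-c\}$ to $\{\xi\ge c\}$, and on which the conditional density is at least $c$. Integrating over these atoms gives $c'>0$ such that
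\begin{equation}\label{e_strip}
\mu(I\times[-1,1])\ge c'|I|\qquad\text{for every interval }I\subset[-c,c].
\end{equation}

Let $y=(\xi_0,0)\in W^u_0$ and let $r$ be small. Choose $\ell$ with $r/\lambda<\lambda^{-\ell}\le r$, and put $I=\lambda^{-\ell}[\xi_0-r,\xi_0+r]$. Then $f^\ell$ maps $I\times[-1,1]$ into $[\xi_0-r,\xi_0+r]\times[-r,r]$. By \eqref{e_strip} and invariance, this square has measure at least $2c'r^2/\lambda$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l_trap}]
The Fr\'echet space $C^\infty(M)^2$ is the union over $j\geq1$ of the closed sets
\[
\{(\varphi,\psi):|\Cor_n(\varphi,\psi)|\le je^{-n/j}\text{ for all }n\}.
\]
By Baire's theorem one of them has an interior point. Since $\Cor_n$ is bilinear, there are $d\in\mathbb N$ and $\gamma>0$ such that
\begin{equation}\label{e_mix}
|\Cor_n(\varphi,\psi)|\le C\|\varphi\|_{C^d}\|\psi\|_{C^d}\,e^{-\gamma n}\qquad\text{for all }\varphi,\psi,n .
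\end{equation}
Fix smooth functions $\psi_1,\psi_2\geq0$ with disjoint supports and positive $\mu$-integrals.

Let $y$ and $\chi_0$ be as in the statement. Fix $\eps>0$ and put $r=e^{-(\chi_0+2\eps)n}$. Take a smooth $\varphi\ge0$ supported in $B(y,r)$, equal to $1$ on $B(y,r/2)$, with $\|\varphi\|_{C^d}\le Cr^{-d}$. By Lemma~\ref{l_tube}, $f^n(B(y,r))$ has diameter at most $2e^{-\eps n}$. For large $n$ it therefore misses the support of one of the $\psi_i$. As $y$ is thick, for this $i$ we have
\[
|\Cor_n(\varphi,\psi_i)|=\int\varphi\,d\mu\int\psi_i\,d\mu\ge c\,r^2,
\]
with $c>0$ independent of $n$. Comparing with \eqref{e_mix} gives $r^{d+2}\le Ce^{-\gamma n}$ for all large $n$. So $(d+2)(\chi_0+2\eps)\ge\gamma$, and we can take $\chi_*=\gamma/(d+2)$.
\end{proof}

\appendix
\section{Technical appendix}

\subsection{Proof of Lemma~\ref{l_sym}}\label{a_sym}
For generic maps this follows from \cite[Section 8]{KLN}. We derive it from Theorem~\ref{t_top} under our hypotheses.

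Pass to an iterate that fixes $q$ and its branches. By Theorem~\ref{t_top}(b), the four branches have a common closure $K$, which is an invariant continuum. Suppose that $p\notin K$. By Theorem~\ref{t_top}(a), $W^u(p)$ is disjoint from $K$. So it lies in an invariant component $U$ of $M\setminus K$. Since $q\in H$, we have $q\in\partial U$. Choose an end $b$ of $U$ with $q\in Z(b)$, and pass to a further iterate fixing $b$.

The invariant continuum $Z(b)$ contains points arbitrarily close to $q$ and different from $q$. Either one of them lies on a local branch of $q$, or their iterates accumulate on a point of a local unstable branch. In both cases $Z(b)$ meets a branch of $q$. By Theorem~\ref{t_top}(a) it contains this branch, and hence its closure $K$. So $K=Z(b)\subset\partial U$, and $K$ has empty interior. By Theorem~\ref{t_top}(c),(d), $K$ is cellular.

A cellular continuum containing a Jordan curve also contains the disc bounded by it. So $K$ contains no Jordan curve. It follows that no stable branch of $q$ meets an unstable one. We now reach a contradiction by an argument of Oliveira \cite{Ol}.

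Let $\Delta\supset K$ be an open disc. Take a linear chart at $q$, with multiplier $\theta>1$, whose domain lies in $\Delta$. Let $\Gamma^u$ and $\Gamma^s$ be the branches containing the positive $\xi$-axis and the positive $\eta$-axis. Put
\[
\Sigma=\{0<\xi\le1,\ \ 0<\eta\le1,\ \ \xi\eta\le\theta^{-2}\}.
\]
Both branches meet $\Sigma$, by Theorem~\ref{t_top}(b). The set $\cl\Sigma\setminus\Sigma$ lies on the two axes, and $\Gamma^u$ does not return to it after passing $(1,0)$. So, starting from $q$, the branch $\Gamma^u$ has a first point $a=(\xi,\eta)$ in $\Sigma$.

The earlier point $f^{-1}(a)=(\xi/\theta,\theta\eta)$ is not in $\Sigma$. This forces $\eta>1/\theta$, and then $\xi<1/\theta$. So $a$ lies above the diagonal. Symmetrically, the first point $a'$ of $\Gamma^s$ in $\Sigma$ lies below the diagonal.

Close the arc of $\Gamma^u$ from $q$ to $a$ by the straight segment $[a,q]$. Close the arc of $\Gamma^s$ from $q$ to $a'$ by $[a',q]$. Apart from $q$, the two segments are disjoint and lie in $\Sigma$, while the two arcs meet $\Sigma$ only at $a$ and $a'$. We thus obtain two Jordan curves in $\Delta$ which meet only at $q$. The four rays at $q$ occur in the order: $\xi$-axis, $[q,a']$, $[q,a]$, $\eta$-axis. They belong alternately to the two curves. So the curves cross exactly once, which is impossible in a disc. \qed

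\subsection{Proof of Lemma~\ref{l_tube}}\label{a_tube}
Suppose that the conclusion fails for infinitely many $n$. Among these, take a subsequence along which $e_n(y_n)$ converges to a measure $\nu'$. By \eqref{e_chi} there is $N$ such that the continuous function $h=\frac1N\log\|Df^N\|\ge0$ satisfies $\int h\,d\nu'<\chi_0+\eps/3$.

Split an orbit segment into blocks of length $N$ in each of the $N$ possible ways, and average the resulting bounds. This gives a constant $C_N$ such that, for all $w$ and $j\geq0$,
\begin{equation}\label{e_blocks}
\log\|Df^j(w)\|\le\sum_{i<j}h(f^iw)+C_N .
\end{equation}
For large $n$ in the subsequence we have $\sum_{i<n}h(f^iy_n)\le(\chi_0+\eps/3)n$ and $C_N\le\eps n/3$. Moreover, the values of $h$ at two points at distance at most $e^{-\eps n}$ differ by less than $\eps/3$.

We prove both bounds of the lemma on the whole ball by induction on $j$. For each $j$, the first bound implies the second by the mean value inequality. If the second holds for all $i<j$, then \eqref{e_blocks} and $h\ge0$ give
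\[
\log\|Df^j(w)\|\le\sum_{i<n}h(f^iy_n)+\frac{\eps n}3+C_N\le(\chi_0+\eps)n .
\]
So the conclusion holds for all large $n$ in the subsequence, a contradiction. \qed

\subsection{Proof of Lemma~\ref{l_ax}}\label{a_ax}
If $f_k$ has a degenerate periodic point, then for some $N$ this point is fixed by $f_k^N$ and $\operatorname{tr}Df_k^N=2$ there. Represent its orbit by real numbers $x_n$, $n\in\Z/N\Z$. For some integers $a_n$ they satisfy
\begin{equation}\label{e_orbit}
k\cos2\pi x_n=L_n(x):=x_{n+1}-2x_n+x_{n-1}-a_n .
\end{equation}
Put $s_n=k\sin2\pi x_n$. The trace equals
\[
P(s)=\operatorname{tr}\prod_n\begin{pmatrix}0&1\\-1&2-2\pi s_n\end{pmatrix}=(-2\pi)^Ns_1\cdots s_N+\text{terms of lower degree}.
\]

There are countably many choices of $N$ and $(a_n)$. For each, the equations \eqref{e_orbit} and $P(s)=2$ define a real analytic set of pairs $(x,k)$. This set is a countable union of connected analytic manifolds. If $\mathcal N$ were uncountable, $k$ would be nonconstant on one of these manifolds. There would then be an analytic arc of solutions $k\mapsto x(k)$.

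We work in the field of meromorphic germs in the variable $k$. Let $E=\C(x_1,\dots,x_N)$, and let $d$ be the dimension of the $\mathbb Q$-span of the $x_n$ modulo constants. The transcendence degree of $E$ over $\C$ is at most $d$. We claim that $k$ is transcendental over $E$. This is clear if $d=0$.

If $d\ge1$ we use Ax's theorem \cite{Ax}: if the power series $w_1,\dots,w_d$ in one variable are linearly independent over $\mathbb Q$ modulo constants, then $\C(w_1,\dots,w_d,e^{w_1},\dots,e^{w_d})$ has transcendence degree at least $d+1$ over $\C$. We apply it to $d$ suitable functions among the $2\pi ix_n$. By \eqref{e_orbit}, each $e^{2\pi ix_n}$ is algebraic over $E(k)$. So $E(k)$ has transcendence degree at least $d+1$, which proves the claim.

The degree in $k$ therefore defines a non-archimedean absolute value on $E(k)$, trivial on $E$, with $|k|=e$. Extend it to an algebraic closure. From $s_n^2=k^2-L_n(x)^2$ we get $|s_n|=e$ for all $n$. Hence $|P(s)|=e^N>1$, which contradicts $P(s)=2$. \qed

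\end{document}
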